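# A sharp dimension inequality for singular local rings, and the conjectures of Kurano–Roberts and Sather-Wagstaff

Claude

*Autonomous unpublished manuscript*

**Abstract.** For primes $P,Q$ of a complete Noetherian local domain $A$ of any characteristic, we prove
$$\operatorname{ht}(P+Q)\le \operatorname{ht}P+\operatorname{ht}Q+\max\{0,\ e(A)-e(A_P)-e(A_Q)+1\},$$
and we show that this bound is sharp. We deduce the conjectures of Kurano–Roberts and Sather-Wagstaff on intersections of symbolic powers, and Sather-Wagstaff's conjectured dimension inequalities.

## 1. Introduction

Write $e(A)$ for the Hilbert–Samuel multiplicity of a Noetherian local ring $(A,\mathfrak n)$. The *excess* of two primes $P,Q$ is
$$c(P,Q)=\operatorname{ht}(P+Q)-\operatorname{ht}P-\operatorname{ht}Q .$$
If $A$ is quasi-unmixed, meaning that $\hat A$ is equidimensional, then
$$c(P,Q)=\dim A/P+\dim A/Q-\dim A-\dim A/(P+Q).$$
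Serre [Se] proved that $c(P,Q)\le 0$ when $A$ is regular.

The paper [SW2] studies four conjectures. The first is due to Kurano and Roberts [KR], and the others to Sather-Wagstaff. In the first two, $(R,\mathfrak m)$ is a regular local ring and $\mathfrak p,\mathfrak q$ are primes with $\sqrt{\mathfrak p+\mathfrak q}=\mathfrak m$ and $\dim R/\mathfrak p+\dim R/\mathfrak q=\dim R$. In the last two, $A$ is quasi-unmixed and $\sqrt{P+Q}=\mathfrak n$.

- **(SP-1)** $\mathfrak p^{(m)}\cap\mathfrak q\subseteq\mathfrak m^{m+1}$ for all $m\ge1$.
- **(SP-2)** $\mathfrak p^{(m)}\cap\mathfrak q^{(n)}\subseteq\mathfrak m^{m+n}$ for all $m,n\ge1$.
- **(ID-1)** If $A/P$ is analytically unramified and $e(A)=e(A_P)$, then $c(P,Q)\le0$.
- **(ID-2)** If $A/P$ and $A/Q$ are analytically unramified and $e(A)<e(A_P)+e(A_Q)$, then $c(P,Q)\le 0$.

### Previous results

Sather-Wagstaff [SW1] proved all four for rings containing a field. That paper also proves (ID-2) when the residue characteristic is part of a system of parameters generating a reduction of $\mathfrak n$.

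The main theorem of [SW2] shows that (SP-$i$) and (ID-$i$) are equivalent, and reduces them to localized polynomial rings over complete unramified discrete valuation rings. The same paper proves (ID-2) with the weaker conclusion $c(P,Q)\le1$.

Kurano and Roberts showed that Serre's positivity conjecture implies (SP-1) for equicharacteristic and for ramified regular local rings. Positivity was proved in 2026 [O1], with further proofs by Ma [Ma] and Lau [La]. This gives the ramified case of (SP-1). I know of no earlier proof of any of the four conjectures in general.

### New results

A ring is *connected in codimension one* if any two minimal primes are joined by a chain of minimal primes $I_0,\dots,I_s$ with $\operatorname{ht}(I_{j-1}+I_j)=1$. Domains have this property, and so do Cohen–Macaulay local rings, by Hartshorne's connectedness theorem.

**Theorem A.** *Let $A$ be a quasi-unmixed Noetherian local ring. Let $P,Q$ be primes such that $A/P$ and $A/Q$ are analytically unramified, and suppose that $c=c(P,Q)\ge1$.*

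*(a) We have $e(A)\ge e(A_P)+e(A_Q)$.*

*(b) If $\hat A$ is connected in codimension one, then*
$$e(A)\ \ge\ e(A_P)+e(A_Q)+c-1 .$$

**Corollary B.** *(SP-1), (SP-2), (ID-1) and (ID-2) hold in every characteristic.*

**Corollary C.** *If $A$ is an analytically irreducible or Cohen–Macaulay local ring, then all primes $P,Q$ satisfy*
$$\operatorname{ht}(P+Q)\le\operatorname{ht}P+\operatorname{ht}Q+e(A)-1.$$

Part (b) goes beyond the conjectures, and to my knowledge it is new even for rings containing a field. Section 6 shows that equality occurs for every triple $(e(A_P),e(A_Q),c)$ of positive integers.

The hypothesis "analytically unramified" is used only to ensure that $e(A_P)$ and $e(A_Q)$ do not drop on passing to $\hat A$. It can therefore be omitted by Lech's conjecture, whose proof is announced in [O2]. The proofs below use none of the 2026 results.

### Method

Over a field, a minimal reduction of $\mathfrak n$ presents $\operatorname{Spec}A$ as an $e(A)$-sheeted cover of a regular scheme. Sather-Wagstaff counts its sheets. For (b) we also force sheets to merge one at a time, following an idea of Gaffney and Lazarsfeld [GL].

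In mixed characteristic, a minimal reduction only gives a map to a hypersurface $W(k)[[X]]/(F)$, as in [SW2]. We substitute Teichmüller lifts for the variables. Then $F$ factors into exactly $e(A)$ distinguished Witt vectors, and these factors serve as the sheets.

The rings involved are perfect and not Noetherian. In place of Krull dimension we use a flat dimension of the residue field, in the spirit of [BIM], and Lemma 4.4 replaces the connectedness theorem. Witt vectors of tilts are also used, for a reduction to the diagonal, in [Ma].

## 2. Reduction to a basic case

Sections 3–5 prove the following statement.

**Theorem 2.1.** *Let $(A,\mathfrak n)$ be a complete local domain with algebraically closed residue field. If $\sqrt{P+Q}=\mathfrak n$, then*
$$c(P,Q)\le\max\{0,\ e(A)-e(A_P)-e(A_Q)+1\}.\tag{$*$}$$

Here we deduce the results of the introduction from it. We use Nagata's theorem [Na, (40.1)] that $e(A_P)\le e(A_{P'})$ for primes $P\subseteq P'$ of a complete local domain.

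**Step 1: removing the condition $\sqrt{P+Q}=\mathfrak n$.** Choose $t_1,\dots,t_h\in\mathfrak n$ forming a system of parameters of $A/(P+Q)$, and let $P'$ be a minimal prime of $P+(t)$. Then $\sqrt{P'+Q}=\mathfrak n$, $c(P',Q)\ge c(P,Q)$ and $e(A_{P'})\ge e(A_P)$. So $(*)$ for $P',Q$ implies $(*)$ for $P,Q$.

**Step 2: additivity.** Let $A$ be complete and equidimensional, with $c=c(P,Q)\geq 1$. For each minimal prime $I$ put
$$\delta_I=e(A/I)-e((A/I)_P)-e((A/I)_Q),$$
where $e(0)=0$. The additivity formula gives
$$e(A)-e(A_P)-e(A_Q)=\sum_I\operatorname{length}(A_I)\,\delta_I.\tag{2.1}$$
A prime containing $I$ has the same height in $A$ and in $A/I$. So if $(*)$ holds for all the domains $A/I$, then
$$\delta_I\ge0\ \text{ for all }I,\qquad \delta_I\ge c-1\ \text{ if }I\subseteq P\cap Q.\tag{2.2}$$
For $I\not\subseteq P\cap Q$, this uses Nagata's theorem.

**Step 3: $(*)$ holds for every complete local domain $A$.** We may assume $c(P,Q)\ge1$. Let $d=\dim A$, and let $k$ be the residue field. Write $A$ as a quotient of a power series ring $R$ over $k$ or over a Cohen ring of $k$. Let $R'$ be the corresponding power series ring over $\bar k$ or $W(\bar k)$, and put $A'=A\otimes_RR'$. Then $A'$ is flat over $A$, has maximal ideal $\mathfrak nA'$, and is equidimensional of dimension $d$. In particular $e(A')=e(A)$.

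Fix a minimal prime $I$ of $A'$ and put $D=A'/I$. Since $H^d_{\mathfrak n}(D)\neq0$, its Matlis dual $\operatorname{Hom}_A(D,\omega_A)$ is nonzero. So $D$ surjects onto a nonzero finitely generated torsion-free $A$-module $N$.

Put $a=\dim A/P$. The functor $H^a_{\mathfrak n}$ is right exact on $A/P$-modules and is nonzero on $N/PN$. Hence $\dim D/PD\ge a$. Thus $PA'$ has a minimal prime $P'\supseteq I$ with $\dim A'/P'=a$. Choose $Q'\supseteq I$ in the same way. Then $c(P',Q')\ge c(P,Q)$.

The closed fibre of $A_P\to A'_{P'}$ is a local ring of a fibre of the flat map $R\to R'$ of regular rings. It is therefore a complete intersection. Lech [Le] proved that multiplicity does not decrease along a flat local map with such a fibre. So $e(A'_{P'})\ge e(A_P)$, and likewise for $Q$. Now (2.1) and (2.2), applied to $A',P',Q'$, give $(*)$ for $A$.

**Step 4: Theorem A for complete $A$.** Part (a) follows from (2.1) and (2.2).

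For (b), note that $(*)$ and Nagata's theorem imply, for primes of any complete local domain $D$,
$$\operatorname{ht}(\mathfrak r+\mathfrak s)\le\operatorname{ht}\mathfrak r+\operatorname{ht}\mathfrak s+e(D)-e(D_{\mathfrak r}).\tag{2.3}$$
Take a shortest chain of minimal primes $I_0,\dots,I_s$ such that $I_0\subseteq P$, $I_s\subseteq Q$, and each $I_{j-1}+I_j$ lies in a height one prime $\mathfrak h_j$. If $s=0$, use (2.1) and (2.2).

Otherwise, $I_0$ is the only member of the chain contained in $P$, and $I_s$ is the only one contained in $Q$. Put $P_0=P$, and let $P_j$ be a prime of least height containing $P_{j-1}+\mathfrak h_j$. Applying (2.3) in $A/I_0,\dots,A/I_s$ gives
$$\begin{aligned}
\operatorname{ht}P_1&\le\operatorname{ht}P+1+\delta_{I_0},\\
\operatorname{ht}P_{j+1}&\le\operatorname{ht}P_j+1+(e(A/I_j)-1)=\operatorname{ht}P_j+\delta_{I_j}\qquad(0<j<s),\\
\operatorname{ht}(P_s+Q)&\le\operatorname{ht}P_s+\operatorname{ht}Q+\delta_{I_s}.
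\end{aligned}$$
Since $P\subseteq P_s$, adding these gives $c\le1+\sum_j\delta_{I_j}$. With (2.1) and (2.2), this proves (b).

**Step 5: completion.** Choose minimal primes $P^*$ of $P\hat A$ and $Q^*$ of $Q\hat A$ of the largest dimension. Then $c(P^*,Q^*)\ge c(P,Q)$. If $A/P$ is analytically unramified, then $A_P\to\hat A_{P^*}$ is flat and its closed fibre is a field, so $e(A_P)=e(\hat A_{P^*})$. The same holds for $Q$. This proves Theorem A and (ID-2). For (ID-1) and Corollary C, argue in the same way, using the lower bound $1$ for each multiplicity that is not known to be preserved.

For (SP-2), and hence (SP-1), we may assume that $R$ is complete, because $\mathfrak p^{(m)}\subseteq(\mathfrak p^*)^{(m)}$ and $\mathfrak q^{(n)}\subseteq(\mathfrak q^*)^{(n)}$. Let $0\ne f\in\mathfrak p^{(m)}\cap\mathfrak q^{(n)}$. In $A=R/(f)$ the two primes have excess $1$. Therefore
$$\operatorname{ord}_{\mathfrak m}f=e(A)\ge e(A_{\mathfrak p})+e(A_{\mathfrak q})\ge m+n.\qquad∎$$

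**Notation for Sections 3 and 5.** Let $A,P,Q$ be as in Theorem 2.1, with residue field $k$. Put
$$d=\dim A,\qquad e=e(A),\qquad m=e(A_P),\qquad n=e(A_Q).$$
We may assume that $c=\dim A/P+\dim A/Q-d\ge1$. In particular, neither $P$ nor $Q$ is maximal.

## 3. Equal characteristic

Choose a coefficient field $k\subseteq A$ and a minimal reduction $(x_1,\dots,x_d)$ of $\mathfrak n$. Then $A$ is finite of rank $e$ over $R=k[[x]]$. The ring $T_0=A/P\otimes_RA/Q$ is a quotient of $(A/P)\hat\otimes_k(A/Q)$ by $d$ elements, so $\dim T_0\ge c$.

For a prime $\mathfrak t$ of $T_0$, let $N(\mathfrak t)$ be the number of $R$-algebra maps $\sigma:A\to\overline{\kappa(\mathfrak t)}$. With $\mathfrak s=\mathfrak t\cap R$, the projection formula gives
$$e=\sum_{\mathfrak r\cap R=\mathfrak s}[\kappa(\mathfrak r):\kappa(\mathfrak s)]\,e(\mathfrak sA_{\mathfrak r};A_{\mathfrak r})\ \ge\ \sum_\sigma e(A_{\ker\sigma}).$$
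The two factors of $T_0$ give one map killing $P$ and one killing $Q$. If $\mathfrak t$ is not maximal, these maps differ, because $\sqrt{P+Q}=\mathfrak n$. So by Nagata's theorem, every nonmaximal $\mathfrak t$ satisfies
$$2\le N(\mathfrak t)\le e-m-n+2.\tag{3.1}$$

**Claim.** *If $j=\dim T_0/\mathfrak t\ge2$, there is a prime $\mathfrak t'\supset\mathfrak t$ with $\dim T_0/\mathfrak t'=j-1$ and $N(\mathfrak t')<N(\mathfrak t)$.*

Let $T$ be a finite extension domain of $T_0/\mathfrak t$ containing the images of all the maps $\sigma$. As $k$ is algebraically closed, $A\hat\otimes_kT$ is a complete local domain [EGA, 7.5.7]. It has dimension $d+j$, and $A\otimes_RT$ is its quotient by $d$ elements.

Every component of $\operatorname{Spec}(A\otimes_RT)$ therefore has dimension $j$ and dominates $\operatorname{Spec}T$. So the components are the graphs of the maps $\sigma$. By Grothendieck's connectedness theorem [SGA2, XIII, 2.1], this spectrum is connected in dimension $j-1$. Hence two distinct maps $\sigma$ agree modulo a prime of $T$ of dimension $j-1$. Since the graphs cover every fibre, the contraction $\mathfrak t'$ of this prime proves the claim.

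Start from a prime of dimension $c$ and apply the claim $c-1$ times. Then (3.1) gives $c+1\le e-m-n+2$, which is $(*)$. ∎

## 4. Perfect algebras

Let $k$ be a perfect field of characteristic $p$. Put
$$S=k[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}],\qquad\mathfrak a=(X_1,\dots,X_d).$$
In this section and the next we use the following conventions.

- An *algebra* is a perfect $S$-algebra.
- *Complete* means $\mathfrak a$-adically complete and separated, and $T\hat\otimes U$ is the completion of $T\otimes_SU$.
- A *torsion module* is a module killed by a power of $\mathfrak a$.
- The letters $q,q'$ denote powers of $p$.

In a perfect ring, sums of radical ideals are radical, and quotients by radical ideals are perfect. For maps of perfect rings $T\to T'$ and $T\to T''$ we have [BS1, Lemma 3.16]
$$T'\otimes^L_TT''=T'\otimes_TT''.\tag{4.1}$$

Let $\operatorname{depth}T$ be the Koszul grade of $\mathfrak a$ on $T$. Recall that the Koszul grade of a finitely generated ideal depends only on its radical, and drops by one modulo a nonzerodivisor in the ideal.

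Call $T$ *$\mathfrak a$-flat* if $\operatorname{depth}T\ge d$, that is, if the sequence $X$ is Koszul-regular on $T$. In that case $\operatorname{Tor}^S_{>0}(M,T)=0$ for every torsion module $M$. Indeed, $X^{1/q}$ is Koszul-regular, so the vanishing holds over each $k[X^{1/q}]$ by dévissage, and we pass to the colimit.

**Lemma 4.1.** *Let $T$ be an algebra and $M$ a torsion $T$-module.*

*(a) The completion $\hat T$ is perfect, $\operatorname{depth}\hat T=\operatorname{depth}T$, and $M\otimes_T^L\hat T=M$.*

*(b) If $U$ is $\mathfrak a$-flat, then $M\otimes^L_T(T\hat\otimes U)=M\otimes_SU$ and $\operatorname{depth}(T\hat\otimes U)\ge\operatorname{depth}T$.*

*Proof.* (a) Frobenius identifies $T/(X^q)$ with $T/(X^{pq})$, so $\hat T$ is perfect.

For $i>0$ and any algebra $T'$, (4.1) gives
$$\varinjlim_qH_i(X^{1/q};T')=\operatorname{Tor}_i^S(k,T')=0.$$
Apply this to the product of copies of $T$ indexed by the elements of $H_i(X;T)$. We obtain a single $q$ for which $H_i(X;T)\to H_i(X^{1/q};T)$ is zero. By Frobenius, $H_i(X^{qq'};T)\to H_i(X^{q'};T)$ is zero for every $q'$.

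So $\hat T$ is the derived completion of $T$. Hence the cone $C$ of $T\to\hat T$ has acyclic Koszul complex on $X$, and the depths agree. The complex $M\otimes^L_TC$ also has acyclic Koszul complex, and its homology is torsion. It is therefore zero.

(b) By (4.1), $M\otimes^L_T(T\otimes_SU)=M\otimes_S^LU=M\otimes_SU$. Likewise $H_i(X;T\otimes_SU)=H_i(X;T)\otimes_SU$. Now apply (a). ∎

A *point* of an algebra $T$ is a ring map $T\to\mathcal O_K$ sending $\mathfrak a$ into the maximal ideal, where $K$ is a complete, algebraically closed, nontrivially valued field of rank one. Note that $\mathcal O_K$ is then a complete $T$-algebra.

**Lemma 4.2.** *An element of a complete algebra $T$ that vanishes at every point is zero.*

*Proof.* Let $t\notin\mathfrak a^NT$, and put $r=dN+1$. Suppose $t$ is integral over $\mathfrak a^rT$. Then for some fixed $s$ and all large $q$,
$$t^q\in\mathfrak a^{r(q-s)}T\subseteq(X_1^{Nq},\dots,X_d^{Nq}).$$
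Taking $q$-th roots gives $t\in\mathfrak a^NT$, a contradiction.

By the valuative criterion for integral dependence, $T$ maps to a valuation ring $O$ with $t\notin\mathfrak a^rO$. Write $\mathfrak aO=\varpi O$; here $\varpi$ is a nonunit. If $\varpi=0$, embed the field $\operatorname{Frac}O$ in some $\mathcal O_K$. Otherwise, localize $O/\bigcap_j\varpi^jO$ at $\sqrt{(\varpi)}$. This is a rank one valuation ring in which $t$ divides $\varpi^r\ne0$, and it is dominated by some $\mathcal O_K$. ∎

Call $T$ *$\mathfrak a$-local* if $\kappa=T/\sqrt{\mathfrak aT}$ is a field. For such $T$ put
$$\nu(T)=\sup\{\,j:\operatorname{Tor}^T_j(M,\kappa)\ne0\text{ for some torsion }T\text{-module }M\,\}.$$

**Lemma 4.3.** *Let $T$ be $\mathfrak a$-local.*

*(a) We have $\nu(\hat T)=\nu(T)$. If $U$ is $\mathfrak a$-flat and $T\hat\otimes U$ is $\mathfrak a$-local, then $\nu(T\hat\otimes U)\ge\nu(T)$.*

*(b) If $L_1,\dots,L_s\subseteq\sqrt{\mathfrak aT}$ are radical ideals with product zero, then $\nu(T)\le\max_i\nu(T/L_i)$.*

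*Proof.* Part (a) follows from Lemma 4.1 by base change of Tor.

For (b), every torsion module has a finite filtration whose quotients are torsion modules over the rings $T/L_i$. For a $T/L_i$-module $M$, (4.1) gives $\operatorname{Tor}^T_*(M,\kappa)=\operatorname{Tor}^{T/L_i}_*(M,\kappa)$. ∎

The next lemma says that two parts of a flat cover, each carrying a section, meet in codimension at most one.

**Lemma 4.4.** *Let $T$ be complete and $\mathfrak a$-local. Let $U$ be $\mathfrak a$-flat with $U/\sqrt{\mathfrak aU}=k$, and put $T'=T\hat\otimes U$. Let $J_1,J_2$ be radical ideals of $T'$ with $J_1\cap J_2=0$. Suppose there are $T$-algebra maps $s_1,s_2:T'\to T$ with $s_i(J_i)=0$. Then $T''=T'/(J_1+J_2)$ satisfies*
$$\nu(T)\le\nu(T'')+1.$$

*Proof.* The rings $T,T',T''$ are local with the same residue field $\kappa$. The residue map of $T'$ factors through each $s_i$.

Fix a torsion $T$-module $M$. For a $T'$-module $N$, let $\Phi(N)\in D(T')$ be the truncation of $M\otimes^L_TN$ to homological degrees $\ge2$. By Lemma 4.1, $\operatorname{Tor}^T_{>0}(M,T')=0$. So the exact sequence
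$$0\to T'\to T'/J_1\oplus T'/J_2\to T''\to0$$
gives an isomorphism $\Phi(T'/J_1)\oplus\Phi(T'/J_2)\cong\Phi(T'')$.

The map $T'/J_i\to\kappa$ factors through $T$, viewed as a $T'$-module via $s_i$, and $\Phi(T)=0$. Therefore $\Phi(T'')\to\Phi(\kappa)$ is zero. It follows that the composite
$$\Phi(T'')\longrightarrow M\otimes^L_TT''\longrightarrow M\otimes^L_T\kappa$$
is zero in $D(T')$.

Apply $-\otimes^L_{T'}\kappa$. By (4.1), the last two objects both become $M\otimes^L_T\kappa$, and the second arrow becomes an isomorphism. So the first arrow becomes zero. If $C$ is the cone of the first arrow, we obtain injections
$$\operatorname{Tor}^T_j(M,\kappa)\hookrightarrow H_j(C\otimes^L_{T'}\kappa).$$
The homology of $C$ lies in degrees $0$ and $1$, and consists of torsion $T''$-modules. On such modules $\operatorname{Tor}^{T'}_*(-,\kappa)=\operatorname{Tor}^{T''}_*(-,\kappa)$, by (4.1). So the right side vanishes for $j>\nu(T'')+1$. ∎

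## 5. Mixed characteristic

Now suppose that $A$ has characteristic $0$ and $k$ has characteristic $p$. Put $V=W(k)\subseteq A$ and $\Lambda=V[[X_1,\dots,X_d]]$. Throughout this section, $\mathfrak r$ denotes any of the three primes $0,P,Q$.

### 5.1. Projection to a hypersurface

**Lemma 5.1.** *There is a finite map $\Lambda\to A$, $X_i\mapsto x_i$, where $(x)$ is a minimal reduction of $\mathfrak n$, whose image $H=\Lambda/(F)$ has the following properties.*

1. *$F(0)$ is a unit times $p^e$.*
2. *$F\in\mathfrak r_\Lambda^{(e(A_{\mathfrak r}))}$, where $\mathfrak r_\Lambda\subseteq\Lambda$ is the preimage of $\mathfrak r$.*
3. *For each $\mathfrak r$ there is $\gamma\in H\setminus\mathfrak r$ such that any map from $H$ to a domain which kills $\mathfrak r\cap H$ but not $\gamma$ has at most one extension to $A$.*

*Proof.* General elements $x_1,\dots,x_d$ of $\mathfrak n$ generate a reduction and make $A$ finite over $\Lambda_0=V[[x_1,\dots,x_{d-1}]]$. Both properties persist if we change $x_d$ by an element of $\mathfrak n^2$.

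For each $\mathfrak r$, consider the finitely many $\Lambda_0$-algebra maps $A\to\overline{\kappa(\mathfrak r\cap\Lambda_0)}$. Two distinct such maps differ on some $y\in\mathfrak n^2$, because $\mathfrak n^2\supseteq t^2A$ for a nonunit $t\in\Lambda_0\setminus\mathfrak r$. For all but finitely many $\lambda\in k$, the element $x_d+[\lambda]y$ separates this pair and every pair already separated by $x_d$. So we may assume that $x_d$ separates all these pairs.

Then $A\otimes_H\overline{\kappa(\mathfrak r\cap H)}$ has exactly one prime. For $\mathfrak r=0$ this says that $H\subseteq A$ is birational, since the characteristic is $0$.

The kernel of $\Lambda\to A$ is a height one prime, say $(F)$. As $H$ is Cohen–Macaulay,
$$e=e(x;A)=e(x;H)=\operatorname{length}V/(F(0)).$$
This is (1). The order of $F$ at $\mathfrak r_\Lambda$ is $e(H_{\mathfrak r\cap H})$, which is at least $e(A_{\mathfrak r})$ by birationality and the projection formula. This is (2).

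Finally, the kernel of $A\otimes_HA\to A$ is finitely generated, and it generates a nilpotent ideal after base change to $\kappa(\mathfrak r\cap H)$. So it does so after base change to $(H/(\mathfrak r\cap H))[1/\gamma]$ for some $\gamma\in H\setminus\mathfrak r$. This gives (3). ∎

### 5.2. Sections

For a complete algebra $T$, there is a natural map $\Lambda\to W(T)$ with $X_i\mapsto[X_i]$. It exists because $p$ and the $[X_i]$ are nilpotent in each $W_r(T/\mathfrak a^sT)$.

Call $\xi\in W(T)$ *distinguished* if $\xi=[z]+pu$ with $z\in\sqrt{\mathfrak aT}$ and $u$ a unit. If one distinguished element divides another, then they are associates, as one sees in $W(T/\sqrt{\mathfrak aT})$.

We use the following known results.

**(F1)** [BS2, §§2–3], [ČS, 2.1.9]. A distinguished $\xi=[z]+pu$ is a nonzerodivisor, and $W(T)/\xi$ is a perfectoid ring with tilt $T$. The functor $T'\mapsto W(T')/\xi$ is an equivalence from $z$-adically complete perfect $T$-algebras to perfectoid $W(T)/\xi$-algebras.

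**(F2)** [BS2, 7.3 and 7.4]. If $R$ is perfectoid and $g\in R$, there is a universal perfectoid $R$-algebra in which $g=0$, and it is a quotient of $R$.

**(F3)** [FF, §§2.2 and 2.4]. At a point, if $\xi\in W(\mathcal O_K)$ is distinguished, then $W(\mathcal O_K)/\xi$ is a rank one valuation ring with algebraically closed fraction field. The image of $[z]$ in it has absolute value $|z|$. An element of $W(\mathcal O_K)$ whose image in the Witt vectors of the residue field is a unit times $p^e$ equals a unit times $\prod_{i=1}^e(p-[z_i])$, with $|z_i|<1$. (Factors of $p$ correspond to $z_i=0$.)

**(F4)** Let $D$ be a complete Noetherian local domain of residue characteristic $p$, with absolute integral closure $D^+$. Every system of parameters of $D/pD$ is a regular sequence on $D^+/pD^+$. This is due to Hochster and Huneke [HH] if $pD=0$, and to Bhatt [Bh] otherwise.

By Lemma 5.1(1) and (F3), at every point $F$ is a product of $e$ distinguished elements. These are prime elements of the domain $W(\mathcal O_K)$.

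A *section* over a complete algebra $T$ is a pair $\sigma=(\xi,f)$, where $\xi$ is distinguished and taken up to units, and $f:A\to W(T)/\xi$ is a $\Lambda$-algebra map. Necessarily $\xi\mid F$. A section over $T$ induces one over every complete $T$-algebra, which we denote by the same letter.

**Lemma 5.2.** *Let $T$ be complete. For each of the following conditions on a complete $T$-algebra $T'$, there is a radical ideal $J\subseteq T$ such that the condition is equivalent to $JT'=0$:*

1. *$\xi_1\cdots\xi_r$ divides $G$ in $W(T')$, for given distinguished $\xi_i\in W(T)$ and given $G\in W(T)$;*
2. *two given sections over $T$ become equal over $T'$.*

*Moreover, an element of $W(T)/\xi$ that vanishes at all points is zero, and $W(T)/\xi$ is $(X)$-adically separated.*

We say that $J$ *defines* the condition.

*Proof.* For (1) with $r=1$, write $\xi_1=[z]+pu$. By (F1) and (F2), the universal perfectoid quotient of $W(T)/\xi_1$ killing $G$ has the form $W(T_1)/\xi_1$. The map $T\to T_1$ is surjective modulo $z$, hence surjective by $z$-adic completeness. Its kernel is the required ideal.

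For $r>1$, let $J$ define divisibility by $\xi_1\cdots\xi_{r-1}$. The completion of $T/J$ is a quotient of $T$, and over it we can write $G=\xi_1\cdots\xi_{r-1}G'$. As distinguished elements are nonzerodivisors, it remains only to impose $\xi_r\mid G'$.

For (2), with sections $(\xi,f)$ and $(\xi',f')$, first impose $\xi\mid\xi'$. Then use (1) to impose $f(y)-f'(y)=0$ for all $y\in A$.

If the class of $G$ in $W(T)/\xi$ vanishes at all points, so does the ideal defining $\xi\mid G$. That ideal is zero by Lemma 4.2, so $\xi\mid G$. Separatedness follows, because it holds at each point by (F3). ∎

If $T$ is $\mathfrak a$-local, any two sections become equal over its residue field. So the ideals in (2) are then proper.

Fix $A^+$, and choose compatible $p$-power roots of the $x_i$ in $A^+$.

**Lemma 5.3.** *For each $\mathfrak r$ there is a complete algebra $B_{\mathfrak r}$ such that:*

1. *$B_{\mathfrak r}/\sqrt{\mathfrak aB_{\mathfrak r}}=k$;*
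2. *$\sqrt{\mathfrak aB_{\mathfrak r}}$ is the radical of an ideal generated by a Koszul-regular sequence of length $\dim A/\mathfrak r$;*
3. *there is a section $\tau_{\mathfrak r}$ over $B_{\mathfrak r}$ that kills $\mathfrak r$.*

*In particular, $B=B_0$ is $\mathfrak a$-flat. There are algebra maps $B\to B_{\mathfrak r}$ taking $\tau_0$ to $\tau_{\mathfrak r}$.*

*Proof.* Put $D=A/\mathfrak r$, and realize $D^+$ as a quotient of $A^+$. The $p$-adic completion of $D^+$ is perfectoid. It equals $W(C)/\xi$, where
$$C=\varprojlim_{\rm Frob}D^+/pD^+,\qquad \xi=p-[p^\flat].$$
Here $t^\flat\in C$ denotes a compatible system of $p$-power roots of $t$. Make $C$ an algebra by $X_i\mapsto x_i^\flat$.

Choose a system of parameters $t$ of $D$, beginning with $p$ if $pD\ne0$. We have $C/p^\flat C=D^+/pD^+$. The element $p^\flat$ is a nonzerodivisor if $pD\neq0$, and is zero otherwise. So by (F4), $t^\flat$ is a regular sequence on $C$. Also $C/\sqrt{(t^\flat)}=k$.

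We claim that $\sqrt{\mathfrak aC}=\sqrt{(t^\flat)}$. Since $(x)$ is $\mathfrak n$-primary, it suffices to show that every prime $\mathfrak t\supseteq\mathfrak aC$ contains $p^\flat$. Some power $p^N$ lies in $(x)A$, so $p^N=\xi u$ in $W(C/\mathfrak t)$. If $p^\flat\notin\mathfrak t$, reduction modulo $p$ shows that $p\mid u$. Cancelling $p$ repeatedly, we find that $\xi$ is a unit in $W(C/\mathfrak t)$. Then $p^\flat$ is a unit in $C/\mathfrak t$. This is impossible, since $C$ is $p^\flat$-adically complete.

Put $B_{\mathfrak r}=\hat C$. Then (1) holds, and (2) follows from Lemma 4.1. The map $A\to W(B_{\mathfrak r})/\xi$ is $V[X]$-linear. It is $\Lambda$-linear because its target is $(X)$-adically separated. This gives (3). The maps $B\to B_{\mathfrak r}$ come from $A^+\to D^+$. ∎

### 5.3. Constructing the $e$ sheets

**Lemma 5.4.** *There is a complete, $\mathfrak a$-flat, $\mathfrak a$-local algebra $E$ with sections $\sigma_i=(\xi_i,f_i)$, $1\le i\le e$, such that $F$ is a unit times $\xi_1\cdots\xi_e$ in $W(E)$.*

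*Proof.* Choose a point $S\to\mathcal O_K$ at which the number $r\le e$ of pairwise nonassociate prime factors of $F$ is as large as possible.

Let $\eta$ be one of these factors. By (F3), the map $H\to W(\mathcal O_K)/\eta$ extends to $A^+$. We can choose compatible roots $x_j^{1/q}\in A^+$ that map to $[X_j^{1/q}]$, because the polynomials $Z^p-y$ split in $A^+$ and the target is a domain. Form the algebra $B$ of Lemma 5.3 with this choice of roots. Tilting gives a point $B\to\mathcal O_K$, extending the chosen point of $S$, at which the distinguished element of $\tau_0$ is associate to $\eta$.

Let $U$ be the completed tensor product of the $r$ algebras obtained in this way. It is $\mathfrak a$-flat. It carries $r$ sections, with distinguished elements $\eta_1,\dots,\eta_r$, and it has a point at which these are pairwise nonassociate.

For each $i<j$, take an element of the ideal defining $\eta_i\mid\eta_j$ that is nonzero at this point. The product $\delta$ of these elements is nonzero, and it vanishes at every point where two of the $\eta_i$ are associates.

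For each tuple $\mu=(\mu_1,\dots,\mu_r)$ of positive integers with sum $e$, let $J_\mu$ define the condition $\prod_i\eta_i^{\mu_i}\mid F$. At a point where $\delta\ne0$, the $\eta_i$ are all the prime factors of $F$, by maximality of $r$. So some $J_\mu$ vanishes there. Lemma 4.2 gives $\delta\prod_\mu J_\mu=0$. Taking the last nonzero partial product, we find $\mu$ and $0\neq\epsilon\in U$ with $\epsilon J_\mu=0$.

We now use a localization trick of Gabber. Put
$$\boldsymbol\epsilon=(\epsilon^{1/p^j})_{j\geq0}\in U^{\mathbb N},\qquad U'=U^{\mathbb N}[1/\boldsymbol\epsilon].$$
The algebra $U'$ is $\mathfrak a$-flat, since products and localizations are exact. We have $J_\mu U'=0$, since $U$ is reduced.

Moreover $\mathfrak aU'\ne U'$. Otherwise there is an $N$ with $\epsilon^{N/p^j}\in\mathfrak aU$ for all $j$. Then $\epsilon^N\in\bigcap_j\mathfrak a^{p^j}U=0$, a contradiction.

Localize $U'$ at a prime minimal over $\mathfrak aU'$, and let $E$ be the completion. It is $\mathfrak a$-flat and $\mathfrak a$-local, and $\prod_i\eta_i^{\mu_i}$ divides $F$ in $W(E)$. Over the residue field of $E$ both elements become a unit times $p^e$, so the quotient is a unit. List the $i$-th section $\mu_i$ times. ∎

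Fix such an $E$. The next lemma shows that the $\sigma_i$ account for the sections $\tau_{\mathfrak r}$ with the expected multiplicities.

**Lemma 5.5.** *At every point of $T=B_{\mathfrak r}\hat\otimes E$, we have $\tau_{\mathfrak r}=\sigma_i$ for at least $e(A_{\mathfrak r})$ indices $i$.*

*Proof.* Write $\tau_{\mathfrak r}=(\xi,f)$, $T^\sharp=W(T)/\xi$ and $\ell=e(A_{\mathfrak r})$. Let $\gamma$ be as in Lemma 5.1(3).

We first show that $f(\gamma)$ is a nonzerodivisor on $T^\sharp$. By Lemmas 4.1 and 5.3, $\operatorname{depth}T\ge\dim A/\mathfrak r$. The ideals $(p,[X])$ and $(\xi,[X])$ of $W(T)$ have the same radical, because $\xi$ is distinguished and a power of $p$ lies in $(x)A$. Both $p$ and $\xi$ are nonzerodivisors. So $(X)$ has the same Koszul grade on $T^\sharp$ as on $T$. Hence every system of parameters of $A/\mathfrak r$ is Koszul-regular on $T^\sharp$.

If $\gamma$ is not a unit, extend it to such a system $t$. A Koszul-regular sequence is quasi-regular, so the initial form of $f(\gamma)$ is a variable in the polynomial ring $\operatorname{gr}_{(t)}T^\sharp$. As $T^\sharp$ is separated by Lemma 5.2, $f(\gamma)$ is a nonzerodivisor.

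Let $\mathfrak d_i\subseteq T^\sharp$ be the ideal generated by $\xi_i$ and the elements $f(y)-\widetilde{f_i(y)}$ for $y\in A$, where the tilde denotes any lift to $W(T)$. This ideal vanishes at a point exactly when $\tau_{\mathfrak r}=\sigma_i$ there.

Consider any point of $T$. The prime $\xi W(\mathcal O_K)$ contracts to a prime $\mathfrak s\supseteq\mathfrak r_\Lambda$ of $\Lambda$. By Lemma 5.1(2) and the Zariski–Nagata theorem [Na, (38.3)], we have $F\in\mathfrak s^{(\ell)}$. Hence $\xi^\ell\mid F$ in $W(\mathcal O_K)$, and at least $\ell$ of the $\xi_i$ are associates of $\xi$ there. For those $i$, the maps $f$ and $f_i$ agree on $H$ at the point. If $f(\gamma)\ne0$ at the point, they agree on $A$, by Lemma 5.1(3).

It follows that for each $\Sigma\subseteq\{1,\dots,e\}$ of size $e-\ell+1$, the ideal $f(\gamma)\prod_{i\in\Sigma}\mathfrak d_i$ vanishes at every point. It is zero by Lemma 5.2. Since $f(\gamma)$ is a nonzerodivisor, $\prod_{i\in\Sigma}\mathfrak d_i=0$.

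So at every point, each such $\Sigma$ contains an index $i$ with $\tau_{\mathfrak r}=\sigma_i$. There are therefore at least $\ell$ such indices. ∎

### 5.4. Proof of Theorem 2.1

Put $T_0=B_P\hat\otimes B_Q\hat\otimes E$. This algebra is complete and $\mathfrak a$-local. We show that
$$c\ \le\ \nu(T_0)\ \le\ \max\{0,\ e-m-n+1\}.$$

**The lower bound.** Put $a=\dim A/P$ and $b=\dim A/Q$. Let $U=B_P\otimes_kB_Q$ and $T_1=B_P\otimes_SB_Q$.

The two sequences of Lemma 5.3(2) together form a Koszul-regular sequence of length $a+b$ in the kernel of $U\to k$. Let $M$ be the quotient of $U$ by this sequence. Then $\operatorname{Tor}^U_{a+b}(M,k)=k$.

The flat dimension of $S$ over $S\otimes_kS$ is at most $d$, because the colimit of the Koszul complexes on the elements $(X_i\otimes1-1\otimes X_i)^{1/q}$ is a flat resolution. By (4.1), $T_1$ has flat dimension at most $d$ over $U$. Consider the spectral sequence
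$$\operatorname{Tor}_j^{T_1}\big(\operatorname{Tor}^U_i(M,T_1),k\big)\ \Longrightarrow\ \operatorname{Tor}^U_{i+j}(M,k).$$
It has a nonzero term with $j\ge a+b-d=c$. The modules $\operatorname{Tor}^U_i(M,T_1)$ are torsion, so $\nu(T_1)\ge c$. Lemma 4.3(a) gives $\nu(T_0)\ge c$.

**The upper bound.** We first prove the following.

**Claim.** *Let $T$ be a complete $\mathfrak a$-local $T_0$-algebra, and let $\Sigma,\Sigma'\subseteq\{1,\dots,e\}$ be nonempty. Suppose that over $T$ we have $\tau_P=\sigma_i$ for all $i\in\Sigma$, and $\tau_Q=\sigma_i$ for all $i\in\Sigma'$. Then*
$$\nu(T)\le\max\{0,\ e-|\Sigma|-|\Sigma'|+1\}.$$

We use descending induction on $|\Sigma|$.

Suppose first that $\Sigma\cap\Sigma'\neq\emptyset$, as happens when $|\Sigma|=e$. Then the section $\tau_P=\tau_Q$ kills $P+Q$. At each point it therefore kills $\mathfrak n$, so all the $X_j$ vanish there by (F3). By Lemma 4.2, $\mathfrak aT=0$. As $T$ is reduced and $\mathfrak a$-local, it is a field, and $\nu(T)=0$.

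Now suppose that $\Sigma\cap\Sigma'=\emptyset$, so that $e-|\Sigma|-|\Sigma'|\ge0$. Put $T'=T\hat\otimes B$, and let $\tau$ be the section $\tau_0$ coming from the new factor $B$. In $T'$, let $J_1$ define the condition $\tau=\tau_P$, and let $L_i$ define $\tau=\sigma_i$. Put
$$J_2=\bigcap_{i\notin\Sigma}L_i.$$
By Lemma 5.5 with $\mathfrak r=0$, at each point of $T'$ the section $\tau$ equals some $\sigma_i$. So $J_1$ or $J_2$ vanishes at each point, and $J_1\cap J_2=0$ by Lemma 4.2.

The maps $B\to B_P\to T$ and $B\to B_Q\to T$ induce $T$-algebra maps $s_1,s_2:T'\to T$. They take $\tau$ to $\tau_P$ and to $\tau_Q$, respectively. Thus $s_1(J_1)=0$. Also $s_2(J_2)=0$, because $\tau_Q=\sigma_i$ for some $i\notin\Sigma$. Lemma 4.4 gives
$$\nu(T)\le\nu(T'')+1,\qquad T''=T'/(J_1+J_2).$$

The ideals $L_iT''$ with $i\notin\Sigma$ have product zero. Over the completion of $T''/L_iT''$ we have $\tau_P=\tau=\sigma_i$, so the induction hypothesis applies there with $\Sigma\cup\{i\}$ in place of $\Sigma$. By Lemma 4.3, $\nu(T'')\le e-|\Sigma|-|\Sigma'|$. This proves the claim.

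Finally, for each pair $(\Sigma,\Sigma')$ with $|\Sigma|=m$ and $|\Sigma'|=n$, let $J_{\Sigma,\Sigma'}\subseteq T_0$ define the equalities of sections in the claim. By Lemma 5.5, one of these ideals vanishes at each point of $T_0$. So their product is zero. Applying the claim to the completions of the rings $T_0/J_{\Sigma,\Sigma'}$, and then Lemma 4.3, gives
$$\nu(T_0)\le\max\{0,\ e-m-n+1\}.$$
This completes the proof of Theorem 2.1, and hence of Theorem A and its corollaries. ∎

## 6. Sharpness

**Proposition 6.1.** *For all $m,n,c\ge1$, there is an excellent, analytically irreducible local domain $(A,\mathfrak n)$ with primes $P,Q$ such that $P+Q=\mathfrak n$ and*
$$c(P,Q)=c,\qquad e(A_P)=m,\qquad e(A_Q)=n,\qquad e(A)=m+n+c-1.$$

*Proof.* Let $k$ be an algebraically closed field. Each example is a positively graded domain over $k$, localized at the origin. Its completion is the product of the graded pieces, which is a domain.

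For $c=1$, take the hypersurface defined by an irreducible form of bidegree $(m,n)$ in the variables $u_0,u_1,u_2$ and $w_0,w_1,w_2$. Put $P=(u)$ and $Q=(w)$.

For $c\ge2$, let
$$D=k[u_0,\dots,u_c,w_0,\dots,w_c]/(u_iw_j-u_jw_i).$$
Let $A$ be the localization at the origin of the subring generated by
$$u_0,\dots,u_{c-1},\ u_c^m,\ w_0^n,\ w_1,\dots,w_c.$$
The ring $D$ is finite over this subring. It is also birational over it, since $w_1/u_1$ lies in the fraction field of the subring. Let $P$ and $Q$ be the primes of $A$ obtained by contracting $(w)D$ and $(u)D$. Then $P+Q=\mathfrak n$, $\dim A=c+2$, and $\dim A/P=\dim A/Q=c+1$. So the excess is $c$.

The residue field of $(w)D$ has degree $m$ over that of $P$. The projection formula gives $e(A_P)\ge m$, and similarly $e(A_Q)\ge n$.

Let $\mathfrak b$ be the ideal generated by the displayed monomials, so that $e(A)=e(\mathfrak b;D)$. Since $\mathfrak b$ is a monomial ideal, this multiplicity does not decrease when the ideal of $D$ is replaced by its initial ideal $(u_jw_i:i<j)$. That initial ideal defines the reduced union of the $c+1$ coordinate spaces with coordinates $u_0,\dots,u_i,w_i,\dots,w_c$, for $0\le i\le c$. On these spaces $\mathfrak b$ has multiplicities $n,1,\dots,1,m$. Thus $e(A)\le m+n+c-1$.

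Theorem A(b) now forces equality in all three estimates. ∎

The connectedness hypothesis in Theorem A(b) cannot be dropped. The union of two $d$-dimensional linear spaces meeting in a point has multiplicity $2$ there, while its two minimal primes have excess $d$.
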